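\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=magenta,linkcolor=blue]{hyperref}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\diam}{diam}
\newcommand{\CAT}{\mathrm{CAT}}

\begin{document}
\title[Smoothing with an upper curvature bound]{Smoothing of polyhedral three-manifolds with an upper curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider three-manifolds which are glued from simplices of constant curvature $k$ and have curvature at most $k$ in the sense of Alexandrov. We prove that every such metric is a uniform limit of smooth Riemannian metrics with sectional curvature at most $k+o(1)$ and locally uniformly positive injectivity radius. The bound $k$ itself can be kept if $k\neq0$, and in the simply connected case also if $k=0$. Moreover, the cone over every $\CAT(1)$ two-sphere is a limit of Hadamard manifolds. A vertex is smoothed by contracting the polar dual of its link to a round point in hyperbolic space.
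\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,d)$ be a complete length space homeomorphic to a three-manifold without boundary, and let $k\in\mathbb R$. We call $X$ \emph{$k$-polyhedral} if it has a locally finite triangulation whose simplices are isometric to simplices in the space form $\mathbb M^3_k$ of curvature $k$. We assume that $X$ has curvature at most $k$, that is, $X$ is locally $\CAT(k)$. The smoothing problem asks for Riemannian metrics $g_j$ with
\begin{equation}\label{eq-problem}
d_{g_j}\to d,\qquad \sec_{g_j}\le k+o(1),\qquad \inj_{g_j}\ge c>0\ \text{ on compact sets}.
\end{equation}
The last condition makes the curvature bound pass to the limit. Without it an upper bound carries little information, since even the three-sphere has metrics of bounded diameter with $\sec\le o(1)$ \cite{Bav87,BG88}.

For surfaces the problem has a positive answer, also without the polyhedral assumption; a complete proof was given by Chowdhury, Hu, Romney and Tsou \cite{CHRT}. In higher dimensions there are obstructions. Lytchak and Nagano \cite[Theorem 1.3]{LN22} proved that all spaces of directions of a locally compact limit as in \eqref{eq-problem} are homeomorphic to spheres. This excludes double suspensions of nontrivial homology spheres in every dimension $n\ge5$, as Berestovskii had conjectured. In dimension four, Davis, Januszkiewicz and Lafont \cite{DJL12} constructed closed locally $\CAT(0)$ cubical manifolds which carry no Riemannian metric of nonpositive curvature.

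Less is known in dimension three. By geometrization, a closed locally $\CAT(0)$ three-manifold has some Riemannian metric of nonpositive curvature (see \cite{DJL12}), but this metric is unrelated to the given one. Cone singularities along disjoint closed geodesics can be removed by the warped products of Gromov and Thurston \cite{GT87}. Ontaneda \cite{Ont20} smooths certain complexes with vertices, by changing the metric at large scales. For \emph{lower} curvature bounds, Lebedeva, Matveev, Petrunin and Shevchishin \cite{LMPS15} approximated nonnegatively curved polyhedral three-manifolds by smooth ones. They realize the link of a vertex as a convex surface in $\mathbb S^3$, and remove an error at the edges by the Ricci flow. That flow does not preserve upper curvature bounds in dimension three. We know of no published solution of \eqref{eq-problem} for three-manifolds with general vertices.

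One step of our approach resembles the recent work of Luo, Wei and Zhou \cite{LWZ26}. They contract a hypersurface of hyperbolic space to a round point while keeping an inequality for the product $\kappa_1\kappa_2$ of two principal curvatures, which by the Gauss equation is a bound on the intrinsic curvature. We work with the polar dual of a contracting surface, where $\kappa_1\kappa_2>0$ becomes an upper curvature bound.

Put $D_k=\pi/\sqrt k$ for $k>0$ and $D_k=\infty$ otherwise. For $p\in X$, let $\ell(p)\in(0,\infty]$ be the infimum of the lengths of nonconstant local geodesics from $p$ to $p$. Our main theorem solves \eqref{eq-problem} for all polyhedral three-manifolds.

\begin{theorem}\label{thm-main}
Let $X$ be a $k$-polyhedral three-manifold of curvature at most $k$. Then there are complete Riemannian metrics $g_j$ on $X$, each smooth for a smooth structure on $X$, such that
\begin{enumerate}
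\item[{\rm(i)}] $\sec_{g_j}\le k+1/j$;
\item[{\rm(ii)}] $|d_{g_j}-d|\le 1/j$ on $X\times X$;
\item[{\rm(iii)}] $\liminf_{j}\inj_{g_j}(p_j)\ge\min\{D_k,\ell(p)/2\}$ whenever $p_j\to p$.
\end{enumerate}
\end{theorem}

In the following cases the error in (i) can be removed.

\begin{corollary}\label{cor-sharp}
Let $X$ be as in Theorem \ref{thm-main}.
\begin{enumerate}
\item[{\rm(a)}] If $k\ne0$ and $X$ is compact, then $d$ is a uniform limit of Riemannian metrics with $\sec\le k$ and a common positive lower bound on the injectivity radius.
\item[{\rm(b)}] If $X$ is globally $\CAT(k)$, and compact in case $k>0$, then $X$ is a pointed Gromov--Hausdorff limit of complete $\CAT(k)$ Riemannian three-manifolds.
\end{enumerate}
\end{corollary}

For cones we need no polyhedral structure. The next result is a converse of the theorem of Lytchak and Nagano in dimension three.

\begin{theorem}\label{thm-cone}
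Let $\Sigma$ be a compact geodesic space. The Euclidean cone over $\Sigma$ is a pointed Gromov--Hausdorff limit of three-dimensional Hadamard manifolds if and only if $\Sigma$ is $\CAT(1)$ and homeomorphic to $S^2$.
\end{theorem}

\begin{remark}
Two questions are not answered here. If $k=0$ and $X$ is not simply connected, we obtain $\sec\le o(1)$, and we do not know whether $\sec\le0$ is always possible. We also do not treat arbitrary non-polyhedral $\CAT(k)$ three-manifolds.
\end{remark}

The main step is a filling theorem for links (Proposition \ref{prop-fill}). We first smooth the edges by a construction whose curvature error tends to zero. After a small enlargement, the link of a vertex is then a smooth two-sphere with curvature less than one and without closed geodesics of length at most $2\pi$. By Schlenker's smooth version \cite{Sch96} of the Hodgson--Rivin theorem \cite{HR93}, it is the polar dual of a convex surface in $\mathbb H^3$. Contracting this surface shrinks the link \emph{monotonically} to a round sphere, through metrics of curvature less than one. When this path is traversed slowly in the radial direction, monotonicity contributes a negative term of first order to the radial curvature, and this term absorbs all errors.

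The division into an edge step and a vertex step, and the use of a convex realization of the link, follow \cite{LMPS15}. The relation between polar duals and the $\CAT(1)$ condition is from \cite{HR93,CD95}. Slowly varying cross-sections were used, for instance, in \cite{FJ89,CN13}.

Section \ref{sec2} contains the facts we need on upper curvature bounds, warped products and convex surfaces. In Section \ref{sec3} we construct the monotone path, and in Section \ref{sec4} we turn it into a negatively curved ball. Theorem \ref{thm-main} is proved in Section \ref{sec5}, and the remaining statements in Section \ref{sec6}.

\section{Preliminaries}\label{sec2}

We write $\sn$ for the solution of $u''+ku=0$ with $u(0)=0$ and $u'(0)=1$, and $\cs=\sn'$. The Gauss curvature of a metric $\sigma$ on a surface is denoted by $K_\sigma$.

\subsection{Upper curvature bounds}
We use the following standard facts from \cite[II.1.4, II.3.14, II.4.16]{BH99}.
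\begin{itemize}
\item In a $\CAT(k)$ space, local geodesics of length less than $D_k$ are minimizing and determined by their endpoints. Hence nonconstant locally geodesic loops have length at least $2D_k$.
\item The $k$-cone over a space $\Sigma$ is $\CAT(k)$ near its apex if and only if $\Sigma$ is $\CAT(1)$.
\item A compact length space of curvature at most $k$ without closed local geodesics of length less than $2D_k$ is $\CAT(k)$.
\end{itemize}
In particular, for $X$ as in Theorem \ref{thm-main}, the link of each vertex is a $\CAT(1)$ two-sphere, and the total angle around each edge is at least $2\pi$.

\begin{lemma}\label{lem-limit}
Let $(Y,d)$ be a proper length space which is a manifold. Let $g_j$ be complete Riemannian metrics on $Y$ with $\sec_{g_j}\le\Lambda$ and $d_{g_j}\to d$ uniformly. Assume that
\begin{itemize}
\item[$(*)$] each $z\in Y$ has a compact connected neighborhood $U$ which, for all large $j$, is a sublevel set of a smooth function defined near $U$ with positive definite $g_j$-Hessian.
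\end{itemize}
Let $\gamma_j$ be nonconstant $g_j$-geodesic loops of bounded length, based at points $p_j\to p$. Then a subsequence converges, together with its lengths, to a nonconstant local geodesic from $p$ to $p$.
\end{lemma}

\begin{proof}
The set $U$ is locally convex for $g_j$. With its induced length metric it has curvature at most $\Lambda$, and its local geodesics are $g_j$-geodesics. The convex function excludes closed ones, so $U$ is $\CAT(\Lambda)$.

Choose $0<\iota<D_\Lambda$ with $B_d(z,4\iota)\subset U$. For large $j$, a $g_j$-geodesic of length at most $\iota$ which meets $B_d(z,\iota)$ lies in $U$, and so does every shorter curve with the same endpoints. Such a geodesic is therefore minimizing in $Y$.

The loops $\gamma_j$ stay in a compact set. By a covering argument, there is $\iota_0>0$ such that, for large $j$, all their subarcs of length at most $\iota_0$ are minimizing. In particular their lengths exceed $\iota_0$. The claim follows from the Arzel\`a--Ascoli theorem.
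\end{proof}

\subsection{Warped products}
If $b$ is a metric on a surface and $\phi>0$, then the eigenvalues of the curvature operator of $b+\phi^2d\theta^2$ are
\begin{equation}\label{eq-warp1}
K_b\quad\text{and the eigenvalues of}\quad-\phi^{-1}\nabla^2\phi .
\end{equation}
For a metric $\sigma$ on a surface, those of $dr^2+f(r)^2\sigma$ are
\begin{equation}\label{eq-warp2}
-\frac{f''}{f}\ \ (\text{twice})\qquad\text{and}\qquad\frac{K_\sigma-f'^2}{f^2}.
\end{equation}

\begin{lemma}\label{lem-glue}
Let $\sigma$ be a metric on $S^2$, and let $f>0$ be of class $C^1$ and smooth on each closed side of $r=r_*$. Assume that $dr^2+f^2\sigma$ has $\sec<\Lambda$ on both closed sides. Then $f$ can be made smooth, keeping $\sec<\Lambda$, by an arbitrarily $C^1$-small change near $r_*$.
\end{lemma}

\begin{proof}
Let $f_\epsilon$ be a mollification of $f$, and let $\xi$ be a cutoff function equal to one near $r_*$. Then $\tilde f=f+\xi(f_\epsilon-f)$ tends to $f$ in $C^1$, and $\tilde f''=(1-\xi)f''+\xi f_\epsilon''+o(1)$. The inequality $f''+\Lambda f\ge c>0$ is linear, so it also holds for $f_\epsilon$. The last expression in \eqref{eq-warp2} involves only $f$ and $f'$.
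\end{proof}

\subsection{Convex surfaces in hyperbolic space}
Let $Z:S^2\to\mathbb H^3\subset\mathbb R^{3,1}$ be a smooth embedding with outward unit normal $\nu$, second fundamental form $h$ and Weingarten map $\mathcal W$. We assume that it is strictly convex, that is, $\kappa_1,\kappa_2>0$. Its polar dual is the spacelike surface $\nu$ in de Sitter space. The \emph{dual metric} is the third fundamental form $\sigma=\langle d\nu,d\nu\rangle$. By the Gauss and Codazzi equations,
\begin{equation}\label{eq-gauss}
K_\sigma=1-\frac1{\kappa_1\kappa_2}<1 .
\end{equation}
A geodesic sphere of radius $\rho$ has dual metric $\cosh^2\!\rho\;g_{\mathbb S^2}$.

We call a smooth metric $\sigma$ on $S^2$ \emph{large} if $K_\sigma<1$ and all its closed geodesics are longer than $2\pi$.

\begin{theorem}[Schlenker \cite{Sch96}]\label{thm-schlenker}
Every large metric on $S^2$ is the dual metric of a smooth strictly convex embedding into $\mathbb H^3$.
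\end{theorem}

The following computation underlies the duality of curvature flows in \cite{Ger15,Yu16}.

\begin{lemma}\label{lem-evol}
Let $Z_t$ be a smooth family of strictly convex embeddings with inward normal speed $F$. After a time-dependent reparametrization, the dual metrics and their area forms satisfy
\begin{equation}\label{eq-evol}
\frac{\partial}{\partial t}\sigma=-2Fh,\qquad
\frac{\partial}{\partial t}d\mu_\sigma=-F\Big(\frac1{\kappa_1}+\frac1{\kappa_2}\Big)d\mu_\sigma .
\end{equation}
\end{lemma}

\begin{proof}
Choose the parametrization with $\partial_tZ=-F\nu-\mathcal W^{-1}\nabla F$. Differentiating $\langle\nu,Z\rangle=0$ and $\langle\nu,\partial_iZ\rangle=0$ gives $\partial_t\nu=-FZ$. Since $\langle Z,\partial_j\nu\rangle=0$ and $\langle\partial_iZ,\partial_j\nu\rangle=h_{ij}$, the first equation follows. The second is obtained by taking the trace with respect to $\sigma$.
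\end{proof}

\section{Contraction of large metrics}\label{sec3}

By \eqref{eq-gauss}, the condition $\kappa_1\kappa_2>1$ considered in \cite{LWZ26} corresponds to $K_\sigma>0$. Our links are very negatively curved near the directions of singular edges, so we need a speed that preserves $\kappa_1\kappa_2>0$. We use the harmonic mean curvature flow
\begin{equation}\label{eq-flow}
\frac{\partial}{\partial t}Z=-\frac{\kappa_1\kappa_2}{\kappa_1+\kappa_2}\,\nu .
\end{equation}

\begin{theorem}[Gulliver--Xu \cite{GX09}, Xu \cite{Xu10}]\label{thm-flow}
For a closed strictly convex initial surface in $\mathbb H^3$, the flow \eqref{eq-flow} has a smooth strictly convex solution on a finite interval $[0,T)$, which contracts to a round point $p$. That is, the surfaces are radial graphs about $p$ of functions $\Theta(t)\tilde u(\cdot,t)$, where $\Theta\to0$ and $\tilde u\to1$ in $C^\infty(\mathbb S^2)$ as $t\to T$.
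\end{theorem}

\begin{proposition}\label{prop-path}
Let $\sigma$ be large. Then there is a smooth path of metrics $\sigma_t$, $t\in[0,1]$, constant near both endpoints, such that $\sigma_1=\sigma$, the metric $\sigma_0$ is round of radius $a>1$, and
\[
\frac{\partial}{\partial t}\sigma_t\ge0,\qquad K_{\sigma_t}<1 .
\]
\end{proposition}

\begin{proof}
Realize $\sigma$ by Theorem \ref{thm-schlenker}, and run \eqref{eq-flow} until a time close to $T$. Continue with the radial graphs of $\Theta\big((1-s)\tilde u+s/2\big)$ for $s\in[0,1]$. As $\tilde u$ is $C^2$-close to one, these graphs are strictly convex and move inward. The last of them is a geodesic sphere.

By \eqref{eq-gauss} and Lemma \ref{lem-evol}, the dual metrics form a piecewise smooth decreasing path with curvature less than one. It ends at a round metric of radius $\cosh(\Theta/2)$. We reverse this path and reparametrize it to be constant near its endpoints and its corner.
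\end{proof}

\begin{remark}
Proposition \ref{prop-path} does not depend on the particular speed: any contraction through strictly convex surfaces will do. One can also interpolate linearly, in the Klein model, between the support function of the convex body and that of a small interior ball.
\end{remark}

The speed \eqref{eq-flow} has the further property that the dual area form shrinks at a constant rate. We record a consequence, which is not used later. The argument is the counterpart for upper bounds of the use of inverse mean curvature flow by Aryan, Han and Zhu \cite{AHZ26}.

\begin{proposition}\label{prop-transport}
Let $\sigma$ be a smooth $\CAT(1)$ metric on $S^2$. Then there is a $1$-Lipschitz map $P:(S^2,\sigma)\to\mathbb S^2$ which pushes the normalized area measure to the normalized area measure. In particular, the Laplace eigenvalues satisfy $\lambda_i(\sigma)\le\lambda_i(\mathbb S^2)$ for all $i$.
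\end{proposition}

\begin{proof}
Assume first that $\sigma$ is large. Along \eqref{eq-flow}, the dual metrics decrease and their normalized area measure is constant, by \eqref{eq-evol}. Let $P_t$ be the reparametrized embedding followed by the radial projection from $p$. By Theorem \ref{thm-flow}, the push-forward of the dual metric under $P_t$ tends uniformly to $g_{\mathbb S^2}$. A subsequential limit of $P_t$ is the required map.

In general, apply this to $(1+\eta)^2\sigma$ and let $\eta\to0$. Composition with $P$ preserves normalized $L^2$ products and does not increase Rayleigh quotients, which gives the last claim.
\end{proof}

\section{Curvature estimate for the filling}\label{sec4}

We now convert the monotone path into a negatively curved ball.

\begin{proposition}\label{prop-fill}
Let $\sigma$ be large and let $\mu>1$. Then the closed three-ball has a smooth metric with $\sec<0$ and the following properties:
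\begin{enumerate}
\item[{\rm(i)}] In polar coordinates it has the form $dr^2+g_r$ with $\partial_rg_r>0$.
\item[{\rm(ii)}] Near the boundary, $g_r=f(r)^2\sigma$ with $1<f'<\mu$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma_t$ be the path from Proposition \ref{prop-path}. Choose $c\in(0,1)$ with $K_{\sigma_t}\le1-c$, and $\alpha>0$ with $e^\alpha<\mu$. For small $\delta>0$ put $q=1+\alpha\delta$, and consider
\[
g=dr^2+r^{2q}\sigma_{\delta\log r},\qquad 1\le r\le e^{1/\delta}.
\]
Below, $C$ denotes constants which depend only on the path and on $\alpha$.

The endomorphism $E=\frac12\sigma_t^{-1}\partial_t\sigma_t$ is self-adjoint and nonnegative. The shape operator of the level spheres is
\[
A=\frac1r\,(qI+\delta E)\ge\frac1rI .
\]
Let $e_1,e_2$ be orthonormal and tangent to a level sphere. The Gauss equation gives
\begin{equation}\label{eq-tan}
\sec(e_1,e_2)=r^{-2q}K_{\sigma_t}-\det A\le-\frac c{r^2}.
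\end{equation}
The radial curvature operator is $-(\partial_rA+A^2)$, and
\[
r^2(\partial_rA+A^2)=q\alpha\delta\,I+(2q-1)\delta E+\delta^2(\partial_tE+E^2).
\]
Here monotonicity enters: since $E\ge0$, both terms of order $\delta$ have the right sign. Thus
\begin{equation}\label{eq-rad}
\sec(e_1,\partial_r)\le-\frac{\alpha\delta-C\delta^2}{r^2}.
\end{equation}
The term $qI/r$ in $A$ is parallel along each level sphere. The Codazzi equation therefore gives
\begin{equation}\label{eq-mix}
|R(e_1,e_2,e_1,\partial_r)|\le\frac{C\delta}{r^{1+q}}\le\frac{C\delta}{r^2}.
\end{equation}

Every plane is spanned by $e_1$ and $\cos\vartheta\,e_2+\sin\vartheta\,\partial_r$ for some such frame and some $\vartheta$. By \eqref{eq-tan}--\eqref{eq-mix}, its curvature satisfies
\begin{align*}
r^2\sec&\le-c\cos^2\vartheta+C\delta|\sin\vartheta\cos\vartheta|-(\alpha\delta-C\delta^2)\sin^2\vartheta\\
&\le-\frac c2\cos^2\vartheta-(\alpha\delta-C\delta^2)\sin^2\vartheta .
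\end{align*}
This is negative for small $\delta$. Near the outer boundary we have $g_r=f^2\sigma$ with $f=r^q$. On that boundary $f'=qe^\alpha$, which lies in $(1,\mu)$ for small $\delta$.

It remains to close the inner boundary. Near $r=1$ the metric is $dr^2+(ar^q)^2g_{\mathbb S^2}$. Since $aq>1$, there are $\omega>0$ and $r_-<1$ such that $\omega^{-1}\sinh\omega(r-r_-)$ has value $a$ and derivative $aq$ at $r=1$. We attach the corresponding ball of constant curvature $-\omega^2$ and apply Lemma \ref{lem-glue} with $\Lambda=0$.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec5}

Let $g_X$ be the metric tensor of $X$ away from the one-skeleton. The construction uses a parameter $\delta_e$ for each edge and parameters $\eta_v,\epsilon_v$ for each vertex. The constants $C$ may depend on the edge or vertex under consideration, but not on these parameters.

\subsection{Smoothing the edges}
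Fix a smooth concave function $\chi:[0,\infty)\to[0,1]$ with $\chi(s)=s$ for $s\le\frac12$ and $\chi(s)=1$ for $s\ge2$. Fix also a smooth nonincreasing function $\zeta$ with $\zeta=1$ on $[0,\frac14]$ and $\zeta=0$ on $[\frac12,\infty)$.

Let $b$ be the metric of $\mathbb M^2_k$, and put $\mathcal Lu=\nabla^2u+ku\,b$. For functions $u$ and $V>0$, with $s=u/V$, and for a function $\omega$ of one variable, we have
\begin{equation}\label{eq-chain}
\mathcal L\big(V\omega(s)\big)=\omega'\mathcal Lu+(\omega-s\omega')\mathcal LV+V\omega''\,ds\otimes ds .
\end{equation}

Let $e$ be an edge with total angle $2\pi\lambda$, where $\lambda\ge1$. Place a copy of $e$ in $\mathbb M^2_k$. Let $y$ be $\sn$ of the signed distance from the geodesic containing $e$. Let $x_0,x_1$ be $\sn$ of the signed distances from the perpendiculars through the two endpoints, positive on the interior of $e$. These three functions satisfy $\mathcal Lu=0$. For $\beta>0$ define
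\[
W=\beta x_1\chi(x_0/x_1),\qquad B=\{x_0>0,\ x_1>0,\ 0\le y<W\}.
\]
By \eqref{eq-chain} and the concavity of $\chi$,
\begin{equation}\label{eq-W}
\mathcal LW\le0 .
\end{equation}

For small $\beta$, the set $B$ is a thin region along $e$ which is a sector near each endpoint. Rotating it around $e$ gives a neighborhood $T_e$ of the open edge in $X$, on which
\[
g_X=b+\lambda^2y^2d\theta^2,\qquad\theta\in\mathbb R/2\pi\mathbb Z .
\]
We fix the numbers $\beta=\beta_e$ so that the sets $T_e$ are disjoint.

We then fix small radii $r_v$, with $6r_v<D_k$, such that the balls $B(v,3r_v)$ are disjoint, conical, and meet only the sets $T_e$ with $v\in e$. We may assume that in such a ball
\begin{equation}\label{eq-polar}
y=\sn r\,\sin\psi,\qquad W=\beta\sn r\,\cos\psi ,
\end{equation}
where $r$ is the distance from $v$ and $\psi$ is the angle with $e$.

For $\delta=\delta_e\in(0,\frac18)$ put
\[
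\varphi(s)=\lambda s-(\lambda-1)\,\delta\,\chi(s/\delta)\,\zeta(s).
\]
We have $0\le\chi'\le1$, $0\le\chi(u)-u\chi'(u)\le1$ and $\zeta'\le0$. Hence, on $[0,1]$,
\begin{equation}\label{eq-varphi}
\begin{gathered}
s\le\varphi\le\lambda s,\qquad \lambda s-\varphi\le C\delta,\qquad 1\le\varphi'\le\lambda+C\delta,\\
-C\min\{s,\delta\}\le\varphi-s\varphi'\le0 .
\end{gathered}
\end{equation}
Moreover, $\varphi''\ge0$ on $[0,\frac14]$ and $|\varphi''|\le C\delta$ on $[\frac14,1]$.

On $T_e$ we replace $g_X$ by
\[
g'=b+\phi^2d\theta^2,\qquad \phi=W\varphi(s),\quad s=y/W .
\]
For $s\ge\frac12$ nothing changes. For $s\le\delta/2$ we have $\phi=y$, so $g'$ is a smooth metric of constant curvature across the open edge. Doing this for all edges gives a smooth metric $g'$ on the complement of the vertices.

\begin{lemma}\label{lem-edge}
On $T_e$ we have $\sec_{g'}\le k+C\delta_eW^{-2}$. Moreover, there are constants $C_e$ such that
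\[
d-\sum_eC_e\delta_e\le d_{g'}\le d .
\]
\end{lemma}

\begin{proof}
By \eqref{eq-chain}, \eqref{eq-W} and $\varphi-s\varphi'\le0$,
\[
\mathcal L\phi\ge W\varphi''\,ds\otimes ds .
\]
The right-hand side is nonnegative for $s\le\frac14$. For $s\ge\frac14$ we have $\phi\ge W/4$, $|\varphi''|\le C\delta$ and $|ds|\le C/W$. The curvature bound now follows from \eqref{eq-warp1}.

Since $\phi\le\lambda y$, we have $g'\le g_X$, and so $d_{g'}\le d$. For the other inequality, use Fermi coordinates along $e$, in which
\[
b=(1-ky^2)\,dt^2+(1-ky^2)^{-1}dy^2 .
\]
Define $\Pi(t,y,\theta)=(t,\phi/\lambda,\theta)$ on each $T_e$, and let $\Pi$ be the identity elsewhere. We have
\begin{equation}\label{eq-dphi}
d\phi=\varphi'\,dy+(\varphi-s\varphi')\,dW .
\end{equation}
By \eqref{eq-varphi}, the map $\Pi$ moves points of $T_e$ by at most $C\delta_e$, and $\Pi^*g_X\le(1+C\delta_e)g'$ on $T_e$.

If the $g'$-length of a curve exceeds the $g'$-distance of its endpoints by less than one, then its part in $T_e$ has $g'$-length at most $\diam_dT_e+1$. Applying $\Pi$ to such curves gives the lower bound for $d_{g'}$.
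\end{proof}

\subsection{The smoothed links}
By \eqref{eq-polar}, the metric $g'$ is still conical on $B(v,3r_v)$:
\[
g'=dr^2+\sn^2\!r\;\sigma_\delta .
\]
Here $\sigma_\delta$ is a smooth metric on the link $\Sigma_v$, depending on the finite collection $\delta=(\delta_e)_{e\ni v}$. On the cap $\{\tan\psi<\beta\}$ around the direction of $e$, it is given by
\[
\sigma_\delta=d\psi^2+w(\psi)^2d\theta^2,\qquad w=\beta\cos\psi\;\varphi(\beta^{-1}\tan\psi).
\]
Outside these caps it is the original spherical metric.

\begin{lemma}\label{lem-link}
For each $\eta>0$, the metric $(1+\eta)^2\sigma_\delta$ is large if all $\delta_e$ with $v\in e$ are sufficiently small.
\end{lemma}

\begin{proof}
Comparing Lemma \ref{lem-edge} with \eqref{eq-warp2} at $r=r_v$ gives $K_{\sigma_\delta}\le1+C\max\delta_e$. By \eqref{eq-varphi} and \eqref{eq-dphi},
\[
w'=\varphi'\cos\psi-\beta(\varphi-s\varphi')\sin\psi,\qquad 0<w'\le(\lambda+C\delta_e)\cos\psi .
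\]

The metric $\sigma_\delta$ is at most the original one. On each cap, consider the map $\psi\mapsto\arcsin(w/\lambda)$ from $\sigma_\delta$ to the original metric. It is $(1+C\delta_e)$-Lipschitz and moves points by at most $C\delta_e$. Thus the distance functions of $\sigma_\delta$ converge uniformly to that of $\Sigma_v$ as $\delta\to0$.

Since $w'>0$, the function $\psi^2$ has positive definite Hessian on each cap. Away from the centers of the caps the metrics converge smoothly. So $(*)$ holds along every sequence $\delta\to0$. As $\Sigma_v$ is $\CAT(1)$, Lemma \ref{lem-limit} shows that closed geodesics of $\sigma_\delta$ have length at least $2\pi-o(1)$. The lemma follows by scaling.
\end{proof}

\subsection{Smoothing the vertices}
Fix $\eta=\eta_v>0$ small, and take $\delta$ as in Lemma \ref{lem-link}. Apply Proposition \ref{prop-fill} to $(1+\eta)^2\sigma_\delta$ with $\mu=1+\eta$. We obtain a negatively curved ball $Q$ with a collar $dr^2+f^2\sigma_\delta$, whose boundary slope $m=f'$ satisfies
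\[
1+\eta<m<(1+\eta)^2 .
\]

Let $Q_\epsilon$ be $Q$ scaled by the factor $\epsilon=\epsilon_v$. For small $\epsilon$ it has $\sec<k$. Its boundary slope is still $m$, and the boundary value $f_\epsilon$ of its warping function is $O(\epsilon)$. Define $m_\epsilon$ and a small $\rho>0$ by
\begin{equation}\label{eq-match}
m_\epsilon\sn\rho=f_\epsilon,\qquad m_\epsilon\cs\rho=m .
\end{equation}
Then $m_\epsilon\to m$ and $\rho\to0$ as $\epsilon\to0$. In particular, $K_{\sigma_\delta}<(1+\eta)^2<m_\epsilon^2$ for small $\epsilon$.

Let $\xi$ be a fixed cutoff function with $\xi=1$ on $[0,r_v/2]$ and $\xi=0$ near $[r_v,\infty)$. On $\{\rho\le r\le r_v\}$ we replace $g'$ by
\[
dr^2+G(r)^2\sigma_\delta,\qquad G=\big(1+(m_\epsilon-1)\xi\big)\sn r .
\]
For $r\le r_v/2$, the expressions in \eqref{eq-warp2} are
\[
k\qquad\text{and}\qquad k+\frac{K_{\sigma_\delta}-m_\epsilon^2}{G^2}<k .
\]
For $r_v/2\le r\le r_v$, the function $G$ is within $C\eta$ of $\sn$ in $C^2$, so $\sec\le k+C\eta$ there.

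Finally we replace $\overline B(v,\rho)$ by $Q_\epsilon$. We identify the two balls by a homeomorphism which extends the identification of their boundaries. By \eqref{eq-match}, the warping functions fit together in $C^1$. Lemma \ref{lem-glue} then gives a smooth metric $g$ on $B(v,r_v)$ with
\begin{equation}\label{eq-vertex}
\sec_g\le k+C\eta_v .
\end{equation}

Outside $B(v,\rho)$, the metrics $g$ and $g'$ are $(1+C\eta)$-bi-Lipschitz. The intrinsic diameter of $\overline B(v,\rho)$ tends to zero with $\epsilon$ for both metrics, so we may assume that it is less than $\eta$. Take an almost shortest curve for one of the two metrics. Its part in $B(v,r_v)$ has length at most $C$. We replace the arc between its first and last points in $\overline B(v,\rho)$ by a short arc for the other metric. After all vertices have been treated, this shows that
\begin{equation}\label{eq-dist}
|d_g-d_{g'}|\le\sum_vC_v\eta_v .
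\end{equation}

\subsection{Choice of parameters and injectivity radius}
Given $j$, we first choose $\eta_v\le1/j$ so small that the errors in \eqref{eq-vertex} and \eqref{eq-dist} are at most $1/(2j)$.

Next we choose $\delta_e\le1/j$ so small that Lemma \ref{lem-link} applies at both endpoints of $e$, that $\sum_eC_e\delta_e\le1/(2j)$, and that $\sec_{g'}\le k+1/j$ outside the balls $B(v,r_v)$. The last condition can be met by Lemma \ref{lem-edge}, because $W$ is bounded below on that part of $T_e$. Finally we choose the $\epsilon_v$.

The resulting metric $g_j$ satisfies (i) and (ii). It is complete by (ii), since $(X,d)$ is proper. To prove (iii), we verify $(*)$ at each $z\in X$.

\emph{Case 1: $z\in\overline B(v,r_v)$ for some vertex $v$.} On $B(v,3r_v)$, the metric $g_j$ has the polar form $dr^2+g_r$ about the center of $Q_\epsilon$, with $\partial_rg_r>0$ for large $j$. The squared radial distance from that center has positive definite Hessian. The fixed set $U=\overline B(v,2r_v)$ is one of its sublevel sets.

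\emph{Case 2: $z$ lies outside these closed balls and on an edge $e$.} Let $\varrho$ be the distance from $z$ in $(B,b)$, and regard $u=\varrho^2/2$ as a function on $T_e$. Near the axis, $g_j$ has constant curvature, so $u$ is smooth and has positive definite Hessian there. Off the axis,
\[
\nabla^2_{g_j}u=\nabla^2_bu+\phi\,\langle\nabla u,\nabla\phi\rangle\,d\theta^2 .
\]
For small $\varrho$ we have $\nabla_b^2u>0$ and
\[
\langle\nabla u,\nabla y\rangle=\frac{\varrho\cs\varrho}{\sn\varrho}\,y\ge\frac y2 .
\]
As $W$ is bounded below near $z$, \eqref{eq-varphi} and \eqref{eq-dphi} give
\[
\langle\nabla u,\nabla\phi\rangle\ge\frac y2-C\varrho s\ge\Big(\frac12-C_z\varrho\Big)y .
\]
Thus $\nabla^2_{g_j}u>0$ on a neighborhood $U=\{\varrho\le\varrho_z\}$ which is independent of $j$.

\emph{Case 3: $z$ is any other point.} Near $z$, the metrics $g_j$ converge smoothly to $g_X$. We use the squared $g_X$-distance from $z$.

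By Klingenberg's lemma, $\inj_{g_j}(p_j)$ is at least the minimum of $D_{k+1/j}$ and half the length of a shortest geodesic loop at $p_j$. Lemma \ref{lem-limit} now gives (iii). This proves Theorem \ref{thm-main}. \qed

\section{Proofs of Corollary \ref{cor-sharp} and Theorem \ref{thm-cone}}\label{sec6}

\subsection{Removing the error}

\begin{proof}[Proof of Corollary \ref{cor-sharp}]
If $k\ne0$ and $j$ is large, the metric $\frac{k+1/j}{k}\,g_j$ has $\sec\le k$, and the factor tends to one. Together with (iii), this proves (a). It also proves (b) for $k<0$ by the Cartan--Hadamard theorem, since $X$ is then simply connected.

If $k>0$ and $X$ is compact and $\CAT(k)$, then $\ell\ge2D_k$. So the injectivity radius is at least $D_k-o(1)$. A further enlargement by a factor $1+o(1)$ makes it at least $D_k$, and the resulting manifolds are $\CAT(k)$.

Now let $X$ be $\CAT(0)$, so that $\ell=\infty$. Fix $p\in X$ and $R>0$, and put $r=d_{g_j}(p,\cdot)$. For large $j$ we have $\inj_{g_j}(p)>R$, and Hessian comparison gives $\nabla^2r^2\ge g_j$ on $\{r<R\}$. The function $u=-\log(1-r^2/R^2)$ therefore satisfies $\nabla^2u\ge R^{-2}g_j$.

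The metric $e^{2u}g_j$ is complete on this open ball. For $g_j$-orthonormal $e_1,e_2$, its sectional curvature satisfies
\begin{align*}
e^{2u}\sec(e_1,e_2)&=\sec_{g_j}(e_1,e_2)-\sum_{i=1}^2\big(\nabla^2u(e_i,e_i)-du(e_i)^2\big)-|du|^2\\
&\le\frac1j-\frac2{R^2}.
\end{align*}
For large $j$ we thus obtain a Hadamard manifold. As $R\to\infty$, the function $u$ tends to zero on bounded sets, so a diagonal sequence converges to $X$.
\end{proof}

\subsection{Cones over arbitrary links}

\begin{proof}[Proof of Theorem \ref{thm-cone}]
If the cone is such a limit, then it is $\CAT(0)$, so $\Sigma$ is $\CAT(1)$. By the theorem of Lytchak and Nagano quoted in the introduction, $\Sigma$ is homeomorphic to $S^2$.

Conversely, let $\Sigma$ be a $\CAT(1)$ two-sphere. By \cite[Section 7]{CHRT}, its distance function is a uniform limit of the distance functions of smooth metrics $\sigma_j$ with $K_{\sigma_j}\le1$. Let $\gamma_j$ be a shortest closed geodesic of $\sigma_j$, of length $L_j$.

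We claim that $L_j$ is bounded away from zero. Otherwise $L_j\to0$ along a subsequence. Then $L_j$ is twice the injectivity radius, so $\gamma_j$ is simple. By uniform convergence, $\gamma_j$ bounds a disc whose diameter tends to zero. A shortest curve from a point of this disc to $\gamma_j$ stays in the disc, so the intrinsic diameter also tends to zero.

Since $\gamma_j$ is a geodesic, the double of the disc is a two-sphere with a $C^2$ metric of curvature at most one. Approximating it, we get real-analytic metrics on $S^2$ with curvature at most two and arbitrarily small diameter. This is impossible. On an analytic two-sphere the cut locus of every point contains a conjugate point \cite{Mye35}, so the diameter is at least $\pi/\sqrt2$. The claim follows.

The injectivity radii of $\sigma_j$ are therefore bounded below. Every subsequence of $\gamma_j$ with bounded length subconverges, together with its lengths, to a closed local geodesic of $\Sigma$. Hence $\liminf L_j\ge2\pi$, and $\hat\sigma_j=(1+\eta_j)^2\sigma_j$ is large for suitable $\eta_j\to0$.

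Apply Proposition \ref{prop-fill} to $\hat\sigma_j$ with $\mu=1+\eta_j$. Extend $f$ beyond the boundary to a smooth convex function which is eventually linear, with slope $m_j\in(1,\mu)$. By \eqref{eq-warp2}, this gives a Hadamard manifold. Outside a compact set it coincides with the cone over $m_j^2\hat\sigma_j$, so its blow-downs converge to that cone. These cones converge to the cone over $\Sigma$, and a diagonal sequence completes the proof.
\end{proof}

\end{document}
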